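\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\e}{\epsilon}
\newcommand{\ga}{\gamma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\pin}{\partial^{-1}}
\newcommand{\Law}{\operatorname{Law}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\fin}{\hfill$\Box$\medskip}

\begin{document}
\begin{center}
{\large\bf Low Mach number limit for all time of the randomly forced 1-D compressible Navier-Stokes equations: convergence to Burgers turbulence}
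\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We determine the low Mach number limit of a viscous barotropic gas in a closed tube, driven by a white-in-time force which does not depend on the Mach number $\e$. Earlier results for this problem let the force vanish with $\e$, and their limits were trivial or linear. For every adiabatic exponent $\ga\ge1$ and large ``ill-prepared'' data, we show that the flow stays within $O(\e)$ of a solution of a stochastic Burgers equation, in mean $H^{-1}$ norm and uniformly for $t\ge0$. The long-time statistics, and in particular all invariant measures, converge at the rate $\e$ to the invariant measure of the Burgers equation with a spatially homogeneous noise. For invariant measures this rate is optimal when $\ga\ne3$. The convergence persists if the viscosity vanishes like a small power of $\e$, and in that regime we obtain the $k^{-2}$ energy spectrum for the compressible Navier-Stokes equations. The uniform bounds come from a linear equation for a power of the Lagrangian Jacobian, adapted from Ou's work on a vacuum free boundary problem.
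\end{abstract}

\section{Introduction}
A viscous barotropic gas in the tube $I=(0,1)$, stirred by a random body force, obeys in dimensionless variables the system
\begin{equation}\label{NS}
\left\{\begin{aligned}
&\rho_t+(\rho u)_x=0,\\
&d(\rho u)+\Big(\rho u^2+\frac{\rho^\ga}{\ga\e^2}\Big)_xdt=\mu u_{xx}\,dt+\rho\,d\xi,\\
&u(0,t)=u(1,t)=0 .
\end{aligned}\right.
\end{equation}
Here $\rho$ is the density, $u$ the velocity, $\mu>0$ the viscosity, $\ga\ge1$ the adiabatic exponent and $\e$ the Mach number. The force is
\begin{equation}\label{noise}
\xi(x,t)=\sum_k f_k(x)W_k(t),\qquad f_k\in H^2\cap H^1_0(I),\qquad \sum_k\|f_k\|_{H^2}^2<\infty,
\end{equation}
where the $W_k$ are independent standard Brownian motions. It is independent of $\e$, it may be arbitrarily large, and it may consist of a single term. The initial data belong to
$$\mathcal X=\Big\{(\rho,u)\in H^1(I)\times H^1_0(I):\ \min\rho>0,\ \int_I\rho\,dx=1\Big\}.$$

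The rigorous theory of the limit $\e\to0$ goes back to Klainerman and Majda \cite{KM} for smooth solutions and to Lions and Masmoudi \cite{LM} for weak solutions. For randomly forced flows on a finite time interval, Breit, Feireisl and Hofmanov\'a \cite{BFH} obtained the stochastic incompressible Navier-Stokes equations in the limit. In a closed tube the only incompressible flow is $u=0$, so all the energy supplied by the force is stored in sound waves.

The long-time statistics of \eqref{NS} were studied by Coti Zelati, Glatt-Holtz and Trivisa \cite{CGT}, who constructed invariant measures for $\ga=1$ and raised the question of their behavior as $\e\to0$. They observed that the formal limit $(\rho,u)=(1,0)$ is incompatible with a nonzero force, and that the measures do concentrate at $(1,0)$ if the force is multiplied by a positive power of $\e$. Chen, Coti Zelati and Yeung \cite{CCY} went further. Assuming that the force tends to zero fast enough with $\e$, they showed that the fluctuations are governed by a linear stochastic acoustic system, at the level of solutions for $\ga\ge1$ and of invariant measures for $\ga=1$. As far as we know, the limit under a fixed force has not been identified.

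The Burgers equation is the natural candidate. Its role in one-dimensional compressible turbulence was argued formally by Tatsumi and Tokunaga \cite{TT}, and its appearance in deterministic weakly nonlinear acoustics is classical (see \cite{MR,Sch,Mas,Dan}). The stochastic Burgers equation is well understood. Sinai \cite{Si} proved its ergodicity, E, Khanin, Mazel and Sinai \cite{EKMS} treated the inviscid case, and Boritchev \cite{Bor} obtained sharp scaling laws for small viscosity (see also \cite{BK}). These are statements about long times. To transfer them to a gas, one needs an approximation which does not deteriorate as $t\to\infty$.

In this paper we prove such an approximation for all $\ga\ge1$, with an error of order $\e$ for all time. It answers the question from \cite{CGT}: the invariant measures converge to a nontrivial limit, which is the invariant measure of a stochastic Burgers equation on the circle. We also compute the first correction to the mean density, which shows that the rate $\e$ cannot be improved if $\ga\neq3$. Finally, we allow the Reynolds number to grow like a small power of $1/\e$ and derive the $k^{-2}$ law for the solutions of \eqref{NS}.

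The first difficulty is to bound the density from above and below, uniformly in $\e$ and $t$, under an unbounded force. We use the key idea of Ou \cite{Ou}, who studied the low Mach and low Froude number limit of a deterministic free boundary problem. In the spirit of Kazhikhov and Shelukhin \cite{KS}, he integrated the momentum equation in the mass variable and obtained a linear equation for the $\ga$-th power of the Jacobian. Its damping and its source carry the same factor $\e^{-2}$, so this factor disappears from the resulting bounds. In \cite{Ou} the damping is the weight of the gas above a particle. In our problem the mean pressure takes its place, and the equation acquires a multiplicative noise with bounded coefficients. From this equation and its spatial derivative we build a Lyapunov function whose constants do not depend on $\e$.

The second difficulty is the accumulation of errors. We remove the nonresonant terms with a corrector, as in \cite{Sch}, and estimate the primitive of the remaining error by duality (cf.\ the adjoint method of \cite{Ev}). The dual equation contracts in $L^1$, and the Lyapunov function shows that the contraction is effective for a fixed fraction of the time. That mixing of an effective equation makes averaging uniform in time is known for semilinear stochastic equations \cite{HK}. Our system is quasilinear and has no smoothing in the density, and we need a rate.

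Section 2 contains the Lagrangian form of the problem and the statements. Auxiliary lemmas are collected in Section 3. We prove the uniform estimates in Section 4 and the limit theorems in Section 5. Global existence for fixed $\e$ is verified in Section 6.

\medskip
\noindent{\bf Notations:}

1) $\T=\mathbb R/2\mathbb Z$, and $\|\cdot\|$ is the $L^2$ norm on $I$ or $\T$. For $g$ on $\T$, $g^\circ$ is $g$ minus its mean, $\pin g$ is the primitive of $g^\circ$ with zero mean, and $\|g\|_{-1}=\|\pin g\|$. We often use $\|g\|_{-1}+\|\pin g\|_{L^\infty}\le C\|g\|_{L^1}$. The sign $\doteq$ means equality up to a term independent of $x$.

2) $\cL X$ denotes the drift of an It\^o process $X$.

3) Unless stated otherwise, $C$ and $c$ are positive constants which may depend on $\ga,\mu,(f_k)$ and the order of a moment, but not on $\e$ or $t$. Exponents $N$ depend only on $\ga$.

\section{Lagrangian reformulation and main results}
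Let the {\it trajectory} $\eta(\cdot,t)$ be the inverse of the map $x\mapsto y=\int_0^x\rho(x',t)dx'$. Set
$$v=u(\eta,t)=\eta_t,\qquad J=\eta_y=\frac1{\rho(\eta,t)},\qquad a=\frac1{\ga\e^2},\qquad p=aJ^{-\ga}.$$
Then \eqref{NS} becomes
\begin{equation}\label{Lag}
J_t=v_y,\qquad dv=\Big(\frac{\mu v_y}{J}-p\Big)_ydt+\sum_kf_k(\eta)\,dW_k,\qquad v|_{y=0,1}=0,\qquad\int_IJ\,dy=1 .
\end{equation}

\begin{thm}\label{T1} (Global existence) Let $\e,\mu>0$. For every initial datum in $\mathcal X$, \eqref{NS} has a unique adapted solution with $(\rho,u)\in C([0,\infty);\mathcal X)$ and $u\in L^2_{loc}([0,\infty);H^2)$ almost surely. The solutions form a Markov process.
\end{thm}
This is a routine extension of the deterministic theory (see \cite{CGT} for $\ga=1$). We give the proof in the last section.

Put $r=(\rho-1)/\e$ and $m=\rho u$. We extend $\rho$ and $r$ as even functions on $\T$, and $u,m,f_k$ as odd functions. The whole state is then encoded in the {\it acoustic variable}
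$$z=r+m ,$$
which has zero mean on $\T$. We measure the size of a solution by
$$\cK=\|\rho\|_{L^\infty}+\|\rho^{-1}\|_{L^\infty}+\|\rho_x\|+\|u\|+\|r\|,\qquad
\cM(t)=\sup_{[t,t+1]}\cK+\int_t^{t+1}(\|u_x\|^2+\|r_x\|^2)ds .$$

\begin{thm}\label{T2} (Uniform estimates for ``ill-prepared'' initial data) For every $q\ge1$ there is $\e_q>0$, independent of the initial data, such that $\e\le\e_q$ and $\cK(0)\le R$ imply
$$\sup_{t\ge0}\E\,\cM(t)^q\le C(R).$$
\end{thm}

Write $f_k=\sum_{n\ge1}f_{kn}\sin n\pi x$ and define
$$\lambda=\frac{\ga+1}8,\qquad\sigma_n^2=\sum_kf_{kn}^2,\qquad
\Xi(x,t)=\sum_{n\ge1}\frac{\sigma_n}{\sqrt2}\big(W_n^c(t)\cos n\pi x+W_n^s(t)\sin n\pi x\big),$$
with independent standard Brownian motions $W^c_n,W^s_n$. We compare $z$ with the zero-mean solutions on $\T$ of
\begin{align}
d\tilde z+\big(\e^{-1}\tilde z+\lambda\tilde z^2\big)_xdt&=\frac\mu2\tilde z_{xx}\,dt+d\xi,\label{Be}\\
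db+\lambda(b^2)_x\,dt&=\frac\mu2b_{xx}\,dt+d\Xi.\label{B}
\end{align}
Equation \eqref{B} has a unique invariant measure $\fm_\mu$, and this measure is translation invariant (Lemma \ref{Lburg}). Let $\cW$ and $\cW_*$ be the Kantorovich distances with costs $\|z-b\|_{-1}$ and $\min(1,\|z-b\|_{-1})$, respectively.

\begin{thm}\label{T3} (Singular limit for all time) There is $\e_0=\e_0(\ga,\mu,(f_k))>0$ such that the following holds for $\e\le\e_0$, $\cK(0)\le R$ and all $t\ge0$.

(i) If $\tilde z$ solves \eqref{Be} with $\tilde z(0)=z(0)$, then
$$\E\|z(t)-\tilde z(t)\|_{-1}\le C(R)\,\e .$$

(ii) The process $\Xi$ can be realized on an extension of the probability space so that the solution of \eqref{B} with a datum $b_0$, $\|b_0\|_{H^1}\le R$, satisfies
$$\E\|z(\cdot+t/\e,t)-b(t)\|_{-1}\le C(R)\big(\sqrt\e+e^{-ct}\|z(0)-b_0\|_{-1}\big).$$

(iii) We have
$$\cW(\Law z(t),\fm_\mu)\le C(R)(\e+e^{-ct}).$$
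\end{thm}

\begin{thm}\label{T4} (Invariant measures and sharpness) Let $\e\le\e_0$, and let $(\rho,u)$ be distributed according to any invariant probability measure of \eqref{NS} on $\mathcal X$. Then
$$\cW(\Law z,\fm_\mu)\le C\e,$$
and the Kantorovich distance for the $L^\infty$ norm is at most $C\e^{1/4}$. With $\mathcal R(x)=\int b(x)b(0)\,\fm_\mu(db)$, we have
\begin{equation}\label{mean}
\frac{\E\rho(x)-1}{\e^2}\to\frac{3-\ga}4\,\mathcal R(2x)\quad\text{in }H^{-1}(\T)\quad\text{as }\e\to0,
\end{equation}
uniformly over the invariant measures. If $\ga\ne3$ and $\xi\not\equiv0$, then $\cW(\Law z,\fm_\mu)\ge c\e$ for small $\e$.
\end{thm}

\begin{rmk}
The stationary velocity therefore converges in law to the odd part of $b$, and not to zero. This explains the inconsistency noted in \cite{CGT}: the continuity equation only forces time averages of $u$ to vanish, while $u$ itself oscillates with a period close to $2\e$. We do not discuss the existence or uniqueness of invariant measures of \eqref{NS}. They exist for $\ga=1$ by \cite{CGT}, and Theorem \ref{T3} (iii) describes the long-time statistics for every $\ga$ without reference to them.
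\end{rmk}

For constants $M>1$ and $T_0>0$, define the layer-averaged energy spectrum
$$\mathsf E_k[z](t)=\frac1{T_0}\int_t^{t+T_0}\frac1k\sum_{k/M\le n\le Mk}\E|\hat z(n,s)|^2ds,\qquad \hat z(n)=\frac12\int_\T ze^{-in\pi x}dx .$$

\begin{thm}\label{T5} (Small viscosity and the $k^{-2}$ law) Suppose that $0<\sum_nn^s\sigma_n^2<\infty$ for every $s$. There are positive constants $\delta,\mu_0,M,T_0,C$ and a function $\omega$ with $\omega(0+)=0$, depending only on $\ga$ and $(f_k)$, such that the following holds for every initial datum in $\mathcal X$.

(i) If $\e^\delta\le\mu\le1$, then $\limsup_{t\to\infty}\cW_*(\Law z(t),\fm_\mu)\le\omega(\e)$.

(ii) If $\e^\delta\le\mu\le\mu_0$, then for all sufficiently large $t$,
$$C^{-1}k^{-2}\le\mathsf E_k[z](t)\le Ck^{-2}\qquad\text{for}\quad C\le k\le(C\mu)^{-1}.$$
\end{thm}

\begin{rmk}
We have not optimized $\delta$, and our proof does not cover $\mu<\e^\delta$.
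\end{rmk}

\section{Preliminaries}
The substitution
\begin{equation}\label{scale}
t'=\mu t,\qquad u'=u/\mu,\qquad \e'=\mu\e,\qquad f_k'=\mu^{-3/2}f_k,\qquad (z',\tilde z',b')=(z,\tilde z,b)/\mu
\end{equation}
reduces all the equations to the case $\mu=1$. We assume $\mu=1$ from now on, except in Lemma \ref{Lbor} and in the proof of Theorem \ref{T5}. We put $F^2=1+\sum_k\|f_k\|_{H^2}^2$, so that $\sum_k\|f_k\|^2_{L^\infty}\le F^2$.

\begin{lem}\label{Lito} Let $X,\cD,G\ge0$ be adapted processes, with $X$ an It\^o process such that $\cL X+\cD\le G^2$ and $d\langle X\rangle\le4G^2X\,dt$. For $q\ge2$,
$$\E\Big(\sup_{[0,T]}X+\int_0^T\cD\,dt\Big)^q\le C_q\,\E\Big(X(0)+\int_0^TG^2dt\Big)^q .$$
If $\cD\ge2X$, then also $\E X(t)^q\le e^{-t}\E X(0)^q+C_q\sup_s\E G(s)^{2q}$. Here $C_q$ depends only on $q$.
\end{lem}
\pf By the Burkholder-Davis-Gundy inequality, the martingale part contributes at most $C_q\E(\sup X\int G^2dt)^{q/2}$ to the first estimate. After localization, this is absorbed by Young's inequality. The second estimate follows from $\cL X^q\le qX^{q-1}(-2X+2qG^2)\le-X^q+C_qG^{2q}$. \fin

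For a process $b$ on $\T$ and an integer $j\ge0$, set
$$\Lambda_j(b)=\sup_{[j,j+1]}\|b\|^2+\int_j^{j+1}\|b_x\|^2dt .$$
We call $b$ {\it tame} if there are constants $L,C,c$ such that, for all $i\ge0$ and $n\ge1$,
\begin{equation}\label{tame}
\E\Lambda_i(b)^6\le C,\qquad \PP\big(\#\{j\in[i,i+n):\Lambda_j(b)>L\}\ge n/3\big)\le Ce^{-cn}.
\end{equation}
The proof of the next lemma uses the weight $1+\theta V$ of \cite{HM}.

\begin{lem}\label{Ltame} Let $V_j\ge1$ be finite, adapted to a filtration $(\mathcal F_j)$, and satisfy $\E[V_{j+1}|\mathcal F_j]\le\frac12V_j+C_0$.

(i) If the law of $V_j$ does not depend on $j$, then $\E V_0\le2C_0$.

(ii) Suppose that $\E V_0<\infty$, that $\Lambda_j(b)$ is $\mathcal F_{j+1}$-measurable, and that $\E[\Lambda_j(b)^6|\mathcal F_j]\le C_0V_j$. Then $b$ is tame, with $L,c$ depending only on $C_0$, and $C$ only on $C_0$ and $\E V_0$.
\end{lem}
\pf By concavity, $\E\min(V_j,K)\le\E\min(2^{-j}V_0+2C_0,K)$. Letting $j\to\infty$ and then $K\to\infty$ gives (i).

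In (ii), $\E V_j$ is bounded, which gives the first inequality in \eqref{tame}. Let $\iota_j$ be the indicator of $\{\Lambda_j(b)>L\}$, where $L\ge1$. Choosing $\theta$ small and then $L$ large, we have
$$\E\big[(1+\theta V_{j+1})(3/2)^{\iota_j}\big|\mathcal F_j\big]\le1+\frac{C_0V_j}{2L}+\frac{3\theta}2\Big(\frac{V_j}2+C_0\Big)\le(3/2)^{1/4}(1+\theta V_j).$$
Hence $\E(3/2)^{\iota_i+\dots+\iota_{i+n-1}}\le C(3/2)^{n/4}$, and Markov's inequality gives the second one. \fin

\begin{lem}\label{Llin} (Linear stability) Let $\beta\in C([0,\infty);H^1(\T))$ have zero mean and let $c_*\in\mathbb R$. Suppose that $g\in C([0,\infty);L^2)\cap L^2_{loc}([0,\infty);H^1)$ satisfies
$$g_t+(c_*+\beta)g_x-\tfrac12g_{xx}\doteq R_1+R_2 .$$

(i) With an absolute constant $C$,
$$\|g^\circ(T)\|\le C\Big(1+\int_0^T\|\beta\|^6dt\Big)^{1/2}\Big[\|g(0)\|+\Big(\int_0^T\|R_1\|_{-1}^2dt\Big)^{1/2}+\int_0^T\|R_2\|dt\Big].$$

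(ii) Suppose that these functions are random, that $\beta=\lambda(b_1+b_2)$ with $b_1,b_2$ tame, and that
$$\E\int_j^{j+1}\|R_1\|_{-1}^2dt+\E\Big(\int_j^{j+1}\|R_2\|dt\Big)^2\le K^2\quad\text{for all }j .$$
Then $\E\|g^\circ(T)\|\le CK+Ce^{-cT}(\E\|g(0)\|^2)^{1/2}$, where $C,c$ depend only on $\lambda$ and the constants in \eqref{tame}.
\end{lem}
\pf A translation removes $c_*$. Given $\varphi(T)$ with zero mean and $\|\varphi(T)\|\le1$, solve
$$\varphi_t+(\beta\varphi)_x+\tfrac12\varphi_{xx}=0$$
backward in time. Then $\varphi$ has zero mean, and
\begin{equation}\label{dual}
\int_\T g\varphi\,dx\Big|_0^T=\int_0^T\!\!\int_\T(R_1+R_2)\varphi\,dxdt .
\end{equation}
In reversed time, $\varphi$ solves the Fokker-Planck equation of a Brownian motion with drift $-\beta$, so its $L^1$ norm does not increase. Let $P(x,\cdot)$ be the transition probability of this diffusion over $[j,j+1]$, and let $P_0(x,\cdot)$ be the one for $\beta=0$. Girsanov's formula and the Cauchy-Schwarz inequality give
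$$P_0(x,S)^2\le P(x,S)\exp\Big(\int_j^{j+1}\|\beta\|_{L^\infty}^2dt\Big).$$
For every Borel set $S$, either $S$ or its complement has length at least $1$, and so has $P_0(x,\cdot)$-measure at least $c_0>0$ for all $x$. Therefore
$$|P(x,S)-P(x',S)|\le1-\delta_j,\qquad\delta_j=c_0^2\exp\Big(-\int_j^{j+1}\|\beta\|^2_{L^\infty}dt\Big).$$
Since $\varphi$ has zero mean, $\|\varphi(t)\|_{L^1}\le\sqrt2\,\theta(t)$, where $\theta(t)=\prod_{[j,j+1]\subset[t,T]}(1-\delta_j)$.

Next, $\|\varphi\|_{L^\infty}\le C\|\varphi\|_{L^1}^{1/3}\|\varphi_x\|^{2/3}$ yields
$$-\frac d{dt}\|\varphi\|^2+\|\varphi_x\|^2\le2\|\beta\|\|\varphi\|_{L^\infty}\|\varphi_x\|\le\frac12\|\varphi_x\|^2+C\|\beta\|^6\theta^2 .$$
By Poincar\'e's inequality, for $0\le\alpha\le1$,
$$\sup_{t\le T}e^{\alpha(T-t)}\|\varphi\|^2+\int_0^Te^{\alpha(T-t)}\|\varphi_x\|^2dt\le C\Theta,\qquad\Theta=1+\int_0^Te^{\alpha(T-t)}\|\beta\|^6\theta^2dt .$$
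Inserting this into \eqref{dual}, we find
$$\|g^\circ(T)\|\le C\Theta^{1/2}\Big[e^{-\alpha T/2}\|g(0)\|+\Big(\int_0^Te^{-\alpha(T-t)}\|R_1\|^2_{-1}dt\Big)^{1/2}+\int_0^Te^{-\alpha(T-t)/2}\|R_2\|dt\Big].$$
The choice $\alpha=0$ gives (i). In (ii), among any $n$ consecutive indices at least $n/3$ satisfy $\Lambda_j(b_1),\Lambda_j(b_2)\le L$, except on an event of probability $Ce^{-cn}$. For these indices $\delta_j$ is bounded below. Thus $\E\theta(t)^4\le Ce^{-c(T-t)}$. Since $\E\|\beta(t)\|^{12}\le C$, we get $\E\Theta\le C$ for small $\alpha>0$, and the Cauchy-Schwarz inequality gives (ii). \fin

Equations \eqref{Be} and \eqref{B} are globally well posed in $H^1$, path by path, and their flows are contractions in $L^1$ (see \cite{BK}). Their initial data are always taken in $H^1$, with zero mean, and independent of the future noise.

\begin{lem}\label{Lburg} Let $b$ solve \eqref{Be} or \eqref{B}. If $\|b(0)\|$ has finite moments of all orders, then $b$ is tame and every moment of $\Lambda_j(b)$ is bounded in $j$. If $\|b_x(0)\|$ has finite moments of all orders, then every moment of $\|b_x(t)\|$ is bounded in $t$. These bounds do not depend on $\e$. Equation \eqref{B} has a unique invariant measure. It is translation invariant and has finite $H^1$ moments of all orders.
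\end{lem}
\pf We have $\cL\|b\|^2+\|b_x\|^2\le F^2$. Since $\|b_x\|_{L^3}^3\le C\|b\|^{5/4}\|b_{xx}\|^{7/4}$, we also have
$$\cL\|b_x\|^2+\tfrac12\|b_{xx}\|^2\le C(F^2+\|b\|^{10}).$$
The bounds follow from Lemma \ref{Lito}, and from Lemma \ref{Ltame} with $V_j=1+\|b(j)\|^{12}$. The Krylov-Bogoliubov argument then gives an invariant measure with the stated moments. By Lemma \ref{Ltame} (i), every invariant measure has finite $L^2$ moments. Lemma \ref{Llin} (ii) with $K=0$, applied to the primitive of the difference of two solutions, proves uniqueness. Translation invariance follows because the law of $\Xi$ is translation invariant. \fin

The following known result is used only for Theorem \ref{T5}.

\begin{lem}\label{Lbor} {\rm(See \cite{Bor,BK})} Suppose that $0<\sum n^s\sigma_n^2<\infty$ for every $s$. There are constants $\mu_1,M,T_0,C$ and a function $\omega_1$ with $\omega_1(t)\to0$ as $t\to\infty$, all independent of $\mu$ and of the initial datum, such that every solution of \eqref{B} satisfies:

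(i) $\cW_*(\Law b(t),\fm_\mu)\le\omega_1(t)$ for $0<\mu\le1$;

(ii) $C^{-1}k^{-2}\le\mathsf E_k[b](2T_0)\le Ck^{-2}$ for $\mu\le\mu_1$ and $C\le k\le(C\mu)^{-1}$.
\end{lem}
In these references (i) is proved for the dual-Lipschitz distance over $L^1$, which dominates $\cW_*$ up to a constant. We may take $\omega_1$ nonincreasing.

\section{Uniform estimates for ``ill-prepared'' initial data}
In this section integrals are taken over $I$ in the variable $y$, and $\e$ is so small that $a\ge1$. Define
$$P(J)=a\int_1^J(1-s^{-\ga})ds,\qquad E=\int\Big(\frac{v^2}2+P(J)\Big),\qquad D=\int\frac{v_y^2}J,\qquad\cQ=e^{\sqrt{2E}},$$
and
$$B[g](y)=\int_0^1J(y')\int_{y'}^yg(s)\,ds\,dy',\qquad\zeta=\log J-B[v],\qquad w=-\zeta_y=v-(\log J)_y .$$
Since $\int J=1$, we have $\|v\|_{L^\infty}^2\le D$ and $|B[g]|\le\|g\|_{L^1}$. In particular $e^{|B[v]|}\le\cQ$, and the functions $B_k=B[f_k(\eta)]$ satisfy $\sum_kB_k^2\le F^2$. Also $1+E\le\cQ$.

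Let $\tau=v_y/J-p=(\log J)_t-p$ be the stress, so that $\int J\tau=-\int Jp$. Using \eqref{Lag}, and integrating by parts in the term which contains $J_t=v_y$, we find
$$dB[v]=(\tau+\Pi)dt+\sum_kB_k\,dW_k,\qquad\Pi=\int(v^2+Jp)=a+\|v\|^2+(\ga-1)\int P .$$
Thus $a\le\Pi\le Ca\cQ$, and
\begin{equation}\label{zeta}
d\zeta=(p-\Pi)dt-\sum_kB_k\,dW_k,\qquad dw=\ga p(v-w)dt+\sum_kf_k(\eta)\,dW_k .
\end{equation}
The pair $(\zeta,v)$ is an It\^o process in $H^1\times L^2$, and the functionals below are smooth on this space.

\begin{lem}\label{L1} {\rm(Basic energy)} There are a functional $\cE$ with $E/2\le\cE\le2E$ and a constant $\kappa>0$ such that
\begin{equation}\label{en}
\E e^{\kappa\cE(t)}\le e^{-t}e^{\kappa\cE(0)}+C,\qquad\E\sup_{[0,1]}\cQ^q\le C_qe^{\kappa\cE(0)/2}\quad\text{for every }q\ge1 .
\end{equation}
\end{lem}
\pf It\^o's formula gives
\begin{equation}\label{dE}
dE=\Big(-D+\frac12\sum_k\|f_k(\eta)\|^2\Big)dt+\sum_k\Big(\int vf_k(\eta)\Big)dW_k .
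\end{equation}
Set $\cE=E-\frac12\int\zeta$, and note that
$$-\int\zeta=\int(J-1-\log J)+\int(1-J)\Big(\int_0^yv\Big).$$
The first term lies between $0$ and $a^{-1}\int P$. By Pinsker's inequality,
\begin{equation}\label{pinsker}
\|J-1\|_{L^1}^2\le2\int(J-1-\log J)\le\frac2a\int P,
\end{equation}
so the second term is at most $E$ in modulus. Hence $E/2\le\cE\le2E$.

Since $P$ is convex, $\Pi-\int p=\|v\|^2-\int P'(J)(J-1)\le\|v\|^2-\int P$. By \eqref{zeta} and \eqref{dE},
$$\cL\cE\le-\tfrac12E+\tfrac12F^2,\qquad d\langle\cE\rangle\le C(1+E)dt .$$
For small $\kappa$ it follows that $\cL e^{\kappa\cE}\le-e^{\kappa\cE}+C$, which proves the first estimate. Moreover, $e^{\kappa\cE(t)}+C(1-t)$ is a nonnegative supermartingale on $[0,1]$, so
$$\PP\Big(\sup_{[0,1]}e^{\kappa\cE}>L\Big)\le CL^{-1}e^{\kappa\cE(0)}.$$
Since $\cQ^q\le C_qe^{\kappa\cE/2}$, the second estimate follows. \fin

We come to the key lemma. Put $\cZ=e^{\ga\zeta}=J^\ga e^{-\ga B[v]}$. By \eqref{zeta},
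\begin{equation}\label{Z}
d\cZ=\frac1{\e^2}\Big(e^{-\ga B[v]}-\frac\Pi a\cZ\Big)dt+\frac{\ga^2}2\cZ\sum_kB_k^2\,dt-\ga\cZ\sum_kB_k\,dW_k .
\end{equation}
This is the stochastic counterpart of the equation in \cite[Lemma 4.2]{Ou}. Define
$$Y=\int\cZ(1+w^2),\qquad A=\int\cZ^{-2}.$$

\begin{lem}\label{L2} {\rm(The Jacobian)} Let $\e$ be small and let $X$ be $Y$ or $A$. There is a random variable $\Upsilon\ge1$, all of whose moments are bounded independently of $\e$ and of the data, such that
\begin{equation}\label{key}
X(t)\le\Big(e^{-t/(2\e^2)}X(0)+C\sup_{[0,1]}\cQ^{2\ga+2}\Big)\Upsilon,\qquad0\le t\le1 .
\end{equation}
Moreover, $\cK+\|w\|\le C(\cQ+Y+A)^N$.
\end{lem}
\pf By \eqref{zeta} and \eqref{Z}, the drift of $\cZ(1+w^2)$ is
$$\cZ\Big[\ga p\big(1+v^2-(v-w)^2\big)-\ga\Pi(1+w^2)+\sum_k\Big(\frac{\ga^2}2B_k^2(1+w^2)+f_k(\eta)^2-2\ga wf_k(\eta)B_k\Big)\Big].$$
Since $\ga p\cZ\le\e^{-2}\cQ^\ga$ and $\ga\Pi\ge\e^{-2}$, we obtain
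$$\cL Y\le\e^{-2}(2\cQ^{\ga+1}-Y)+CY .$$
The drift of $\cZ^{-2}$ is $2\ga\cZ^{-2}(\Pi-p+\ga\sum_kB_k^2)$. Since $\ga p\cZ\ge\e^{-2}\cQ^{-\ga}$ and $\int\cZ^{-3}\ge A^{3/2}$,
$$\cL A\le\e^{-2}\big(C\cQ-2\cQ^{-\ga}A^{1/2}\big)A+CA .$$
In both cases $d\langle X\rangle\le CX^2dt$. Hence the martingale part $\mathfrak M$ of $\log X$ satisfies $d\langle\mathfrak M\rangle\le C\,dt$. Furthermore, for small $\e$ and a large constant $C_1$,
$$\cL\log X\le-\frac1{2\e^2}\qquad\text{whenever}\quad X\ge C_1\cQ^{2\ga+2}.$$
Integrate $d\log X$ from the last time $s\le t$ at which $X\le C_1\cQ^{2\ga+2}$, or from $0$ if there is no such time. This gives \eqref{key} with $\Upsilon=\exp(2\sup_{[0,1]}|\mathfrak M|)$.

Finally, $\cZ_y=-\ga\cZ w$ and the Cauchy-Schwarz inequality give
$$\|\cZ^{1/2}\|_{L^\infty}\le C\int\cZ^{1/2}(1+|w|)\le CY^{1/2},\qquad
\|\cZ^{-1/2}\|_{L^\infty}\le C\int\cZ^{-1/2}(1+|w|)\le C(AY)^{1/2}.$$
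So $J$, $J^{-1}$, $\|w\|$ and $\|(\log J)_y\|$ are bounded by a polynomial in $\cQ,Y,A$. The same is true of $\e^{-1}\|J-1\|$, because $P''=\e^{-2}J^{-\ga-1}$. Returning to the variable $x$, we obtain the bound for $\cK$. \fin

We also need the functional of Kanel' \cite{Ka} and Bresch and Desjardins \cite{BD},
$$H=E+\int\Big(\frac{w^2}2+P(J)\Big).$$
Since $\frac d{dt}\int P=-\int\ga pv(\log J)_y$, equations \eqref{zeta} and \eqref{dE} give
\begin{equation}\label{BD}
\cL H+\cD\le F^2,\qquad d\langle H\rangle\le4F^2H\,dt,
\end{equation}
where
$$\cD=D+\int\ga p(\log J)_y^2\,dy=\int_I(u_x^2+\rho^{\ga-3}r_x^2)\,dx .$$

\begin{lem}\label{L3} {\rm(Lyapunov function)} Given $q\ge1$, there are $n$ and $\e_q>0$ such that, for $\e\le\e_q$, the function $\cV=e^{\kappa\cE}+Y^n+A^n$ satisfies
\begin{equation}\label{lyap}
\E\cV(1)\le\frac12\cV(0)+C,\qquad\sup_{t\le1}\E\cV(t)+\E\cM(0)^q\le C\cV(0).
\end{equation}
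\end{lem}
\pf By \eqref{en}, \eqref{key} and the Cauchy-Schwarz inequality,
$$\E\cV(1)\le e^{-1}e^{\kappa\cE(0)}+C_ne^{-n/(2\e^2)}(Y^n+A^n)(0)+C_ne^{\kappa\cE(0)/4}.$$
This gives the first inequality when $\e$ is small. The same estimates show that $\sup_{t\le1}\E\cV(t)$ and $\E\sup_{[0,1]}(\cQ+Y+A)^n$ are at most $C\cV(0)$. By \eqref{BD} and Lemma \ref{Lito}, $\E(\int_0^1\cD\,dt)^{2q}\le C(1+H(0))^{2q}$. Since
$$\cM(0)\le C\sup_{[0,1]}\cK^N\Big(1+\int_0^1\cD\,dt\Big),$$
the last assertion of Lemma \ref{L2} completes the proof when $n$ is large. \fin

\noindent{\bf Proof of Theorem \ref{T2}.} If $\cK(0)\le R$, then $\cV(0)\le C(R)$ independently of $\e$. By \eqref{lyap} and the Markov property, $\E\cM(t)^q\le C\E\cV(t)\le C(1+2^{-t}\cV(0))$. \fin

\section{Singular limit}
In Sections 5.1 and 5.2 we fix a large $q$, depending only on $\ga$, take $\cV$ from Lemma \ref{L3}, and assume $\e\le\e_0:=\min(\e_q,1/2)$.

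\subsection{Removal of the nonresonant terms}
Put $\check z(x)=z(-x)=r-m$ and $\fd=1+\|u_x\|+\|r_x\|$. Then $\|u\|_{L^\infty}+\|r\|_{L^\infty}\le C\fd$, $\|z\|\le C\cK^2$ and $\|z\|_{H^1}\le C\cK\fd$. With the operator $d_\e=d+\e^{-1}\partial_x\,dt$, system \eqref{NS} takes on $\T$ the form
\begin{equation}\label{dz}
d_\e z=\Sigma_x\,dt+\rho\,d\xi,\qquad d_\e\check z=\frac2\e\,\partial_x\check z\,dt-\Sigma_x\,dt-\rho\,d\xi,
\end{equation}
where
$$\Sigma=u_x-mu-\frac{\rho^\ga-1-\ga(\rho-1)}{\ga\e^2}.$$
Let $\lambda'=(\ga-3)/4$. Using $u=m-\e ru$ and Taylor's formula, we write
\begin{equation}\label{Sig}
\Sigma=m_x-m^2-\frac{\ga-1}2r^2+\e G_0=\frac12z_x-\lambda z^2-\mathcal O+\e G_0,\qquad
\mathcal O=\frac12\partial_x\check z+\lambda\check z^2+\lambda'z\check z .
\end{equation}
Here $G_0$ is the sum of $-(ru)_x+rum$ and a term bounded by $C\cK^{|\ga-3|}|r|^3$. Thus $\|\Sigma\|+\|G_0\|_{-1}\le C\cK^N\fd$.

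To remove $\mathcal O$, introduce the corrector
$$\Gamma=\frac12\check z+\lambda\,\pin(\check z^2)+\lambda'z\,\pin\check z .$$
By \eqref{dz}, It\^o's formula and the identity $\pin(\check z\Sigma_x)\doteq\check z\Sigma-\pin(\Sigma\,\partial_x\check z)$,
\begin{equation}\label{dG}
d_\e\Gamma\doteq\Big(\frac2\e\mathcal O+G_1+G_2\Big)dt+\sum_k\Gamma_k\,dW_k,
\end{equation}
with
\begin{align*}
G_1&=-\tfrac12\Sigma_x-2\lambda\check z\Sigma+\lambda'(\Sigma_x\pin\check z-z\Sigma^\circ)+\sum_k\big[\lambda\,\pin(\rho^2f_k^2)-\lambda'\rho f_k\,\pin(\rho f_k)\big],\\
G_2&=2\lambda\,\pin(\Sigma\,\partial_x\check z),\\
\Gamma_k&=-\tfrac12\rho f_k-2\lambda\,\pin(\check z\rho f_k)+\lambda'\big[\rho f_k\,\pin\check z-z\,\pin(\rho f_k)\big].
\end{align*}
Set $g_k=\pin(rf_k)+\frac12\Gamma_k$. We write $\Sigma_x\pin\check z=(\Sigma\,\pin\check z)_x-\Sigma\check z$ and estimate products of two $L^2$ functions in $L^1$. With $C$ depending only on $\ga$, this gives
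\begin{equation}\label{res}
\begin{gathered}
\|\Gamma\|+\sum_k\|g_k\|^2\le CF^2\cK^N,\qquad\|G_2\|\le C\cK^N\fd^2,\\
\|\Gamma_x\|+\|G_0\|_{-1}+\|G_1\|_{-1}\le CF^2\cK^N\fd .
\end{gathered}
\end{equation}
Let $\chi$ solve
$$d_\e\chi=\tfrac12\chi_{xx}\,dt+\sum_kg_k^\circ\,dW_k,\qquad\chi(0)=0 .$$
Lemma \ref{Lito} applies to $X=\|\chi\|^2$, with dissipation $\|\chi_x\|^2\ge2X$ and $G^2=\sum_k\|g_k\|^2$.

Now let $\tilde z$ solve \eqref{Be}, and put
$$\Psi=\tfrac12\Gamma-\chi,\qquad g=\pin(z-\tilde z)+\e\Psi,\qquad\beta=\lambda(z+\tilde z).$$
By \eqref{dz}--\eqref{dG}, the term $\mathcal O$ and all the stochastic integrals cancel in $d_\e g$. Since $z-\tilde z=g_x-\e\Psi_x$, we arrive at
\begin{equation}\label{geq}
g_t+(\e^{-1}+\beta)g_x-\frac12g_{xx}\doteq\e\Big(\beta\Psi_x-\frac14\Gamma_{xx}+G_0+\frac12G_1\Big)+\frac\e2G_2=:R_1+R_2 .
\end{equation}

\begin{lem}\label{L4} Let the initial data be random, with $\E\cV(0)<\infty$ and with all moments of $\|\tilde z(0)\|$ finite. Then
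$$\E\|z(t)-\tilde z(t)\|_{-1}\le C\e+Ce^{-ct}\big(\E\|z(0)-\tilde z(0)\|_{-1}^2\big)^{1/2},$$
where $C$ depends on the data only through bounds for these expectations.
\end{lem}
\pf We have $\Lambda_j(z)\le C\cM(j)^4$. Hence $z$ is tame by Lemmas \ref{Ltame} and \ref{L3}, and $\tilde z$ is tame by Lemma \ref{Lburg}. By \eqref{res} and Lemmas \ref{Lito} and \ref{L3}, $\E\Lambda_j(\Gamma)^2+\E\Lambda_j(\chi)^2\le C$. Moreover, $\|\beta\Psi_x\|_{-1}\le C\|\beta\|\|\Psi_x\|$ and $\|\Gamma_{xx}\|_{-1}=\|\Gamma_x\|$. Together with \eqref{res}, this shows that \eqref{geq} satisfies the hypothesis of Lemma \ref{Llin} (ii) with $K=C\e$. It remains to note that $\|z-\tilde z\|_{-1}\le\|g^\circ\|+\e\|\Psi\|$. \fin

\subsection{Averaging of the force}
The function $\tilde b(x,t)=\tilde z(x+t/\e,t)$ solves \eqref{B} with $\Xi$ replaced by
$$\Xi^\e(x,t)=\sum_k\int_0^tf_k(x+s/\e)\,dW_k(s).$$
Let $t_j=2\e j$. The increments of $\Xi^\e$ over the cells $[t_j,t_{j+1}]$ are independent centered Gaussian fields with covariance $\e\sum_n\sigma_n^2\cos n\pi(x-x')$. This is exactly the law of the increments of $\Xi$.

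Take a copy $\Xi'$ of $\Xi$, independent of everything else, and let $\mathcal I$ denote piecewise linear interpolation in time at the points $t_j$. We realize $\Xi$ as
$$\Xi=\Xi'-\mathcal I\Xi'+\mathcal I\Xi^\e .$$
This has the correct law, because the Brownian bridges $\Xi'-\mathcal I\Xi'$ are independent of $\mathcal I\Xi'$. Let $\mathcal G_j$ be generated by the initial data and by $(W_k)$ and $\Xi'$ up to time $t_j$. The difference $\Delta=\Xi^\e-\Xi=(1-\mathcal I)(\Xi^\e-\Xi')$ vanishes at each $t_j$. On $[t_j,t_{j+1}]$ it is Gaussian, centered and independent of $\mathcal G_j$, and
\begin{equation}\label{Del}
\big(\E\|\Delta(t)\|_{H^2}^l\big)^{1/l}\le C_lF\sqrt\e\qquad\text{for every }l\ge1,
\end{equation}
with $C_l$ depending only on $l$.

Let $b$ solve \eqref{B} with $b(0)=\tilde b(0)$, and now put $\beta=\lambda(\tilde b+b)$. Then $h=\pin(\tilde b-b-\Delta)$ satisfies
\begin{equation}\label{heq}
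h_t+\beta h_x-\tfrac12h_{xx}\doteq\tfrac12\Delta_x-\beta\Delta,\qquad h(0)=0 .
\end{equation}

\begin{lem}\label{L5} If $\|b(0)\|_{H^1}$ has finite moments of all orders, then $\E\|h(t)\|\le C\e$ for all $t\ge0$. Consequently
$$\E\|\tilde b(t)-b(t)\|_{-1}\le C\sqrt\e,\qquad\E\|\tilde z(t_j)-b(t_j)\|_{-1}\le C\e .$$
\end{lem}
\pf For $t\in[t_j,t_{j+1})$ put $\beta^\flat(t)=\beta(t_j)$, which is $\mathcal G_j$-measurable. By Lemma \ref{Lburg}, every moment of $\|b(t)\|_{H^1}+\|\tilde b(t)\|_{H^1}$ is bounded. The equations for $b$ and $\tilde b$ then give $\E\|\beta(t)-\beta^\flat(t)\|_{-1}^4\le C\e^2$. Define
$$\Phi(t)=\int_0^te^{s-t}\big(\tfrac12\Delta_x-\beta^\flat\Delta\big)ds .$$
For fixed $t$, the contributions of the cells to this integral are martingale differences in $H^1$. By \eqref{Del}, the $j$-th one has norm at most $C\e^{3/2}e^{t_j-t}$ in $L^4(\PP;H^1)$. Burkholder's inequality gives
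$$\big(\E\|\Phi(t)\|_{H^1}^4\big)^{1/2}\le C\sum_{t_j\le t}\e^3e^{2(t_j-t)}\le C\e^2 .$$
The function $h-\Phi$ solves \eqref{heq} with the right-hand side
$$R_1=(\beta^\flat-\beta)\Delta+\Phi-\beta\Phi_x+\tfrac12\Phi_{xx}.$$
Since $\|(\beta^\flat-\beta)\Delta\|_{-1}\le C\|\beta^\flat-\beta\|_{-1}\|\Delta\|_{H^1}$, we have $\E\|R_1(t)\|_{-1}^2\le C\e^2$. Both $b$ and $\tilde b$ are tame, so Lemma \ref{Llin} (ii) gives the bound for $h$. The other two bounds follow from \eqref{Del}, $\Delta(t_j)=0$ and $\tilde b(t_j)=\tilde z(t_j)$. \fin

\noindent{\bf Proof of Theorem \ref{T3}.} Part (i) is Lemma \ref{L4}. Part (ii) follows from Lemmas \ref{L4} and \ref{L5} with $\tilde z(0)=b_0$. For (iii), let $\tilde z(0)=b(0)$ have the law $\fm_1$, independently of the noise. The same two lemmas give
\begin{equation}\label{grid}
\cW(\Law z(t_j),\fm_1)\le C(\e+e^{-ct_j}),
\end{equation}
where $C$ depends on the datum only through a bound for $\E\cV(0)$. For $t=s+t_j$ with $0\le s<2\e$, we apply \eqref{grid} to the solution started at time $s$, using $\E\cV(s)\le C\cV(0)$. \fin

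\noindent{\bf Proof of Theorem \ref{T4}.} By Lemmas \ref{Ltame} (i) and \ref{L3}, a stationary solution satisfies $\E\cV+\E\cM^q\le C$. Letting $j\to\infty$ in \eqref{grid} gives $\cW(\Law z,\fm_1)\le C\e$. Choose a coupling with $\E\|z-b\|_{-1}\le C\e$. By stationarity, $\E\|z_x\|^2+\E\|b_x\|^2\le C$. The inequality $\|g\|_{L^\infty}\le C\|g\|_{-1}^{1/4}\|g_x\|^{3/4}$, valid for $g$ with zero mean, now gives $\E\|z-b\|_{L^\infty}\le C\e^{1/4}$.

Taking expectations in \eqref{dz}, we get $\E z=\e\,\E\Sigma^\circ$. As $\Sigma$ is even, this means that $\E m=0$ and $\E r=\e\,\E\Sigma^\circ$. By \eqref{Sig},
$$\frac{\E\rho-1}{\e^2}=-\E\big[\lambda(z^2+\check z^2)+\lambda'z\check z\big]^\circ+\e\,\E G_0^\circ .$$
The last term is $O(\e)$ in $H^{-1}$. Since $\E\|z-b\|\to0$ and the fourth moments of $\|z\|$ and $\|b\|$ are bounded, we may replace $z$ by $b$ in the first term, with an error tending to zero in $L^1$. By translation invariance, $\E b(x)^2$ is constant and $\E\,b(x)b(-x)=\mathcal R(2x)$. The function $\mathcal R$ has zero mean, so \eqref{mean} follows.

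If $\xi\not\equiv0$, then $\mathcal R(0)>0$, and $\mathcal R$ is continuous. Since $\E b=0$, we have $\cW(\Law z,\fm_1)\ge\|\E z\|_{-1}=\e^{-1}\|\E\rho-1\|_{-1}$. For $\ga\ne3$ and small $\e$ this is at least $c\e$. \fin

\subsection{Small viscosity}
Under \eqref{scale}, a small viscosity corresponds to a large $F$. In the next two lemmas the constants depend only on $\ga$ and on the order of the moments.

\begin{lem}\label{L6} There is $c_1>0$ such that $H\le c_1/\e$ implies $\frac12\le J\le2$, and such that $\e F\le c_1$ implies
$$\limsup_{t\to\infty}\E H(t)^2\le CF^8$$
for every initial datum.
\end{lem}
\pf The function $J$ takes the value $1$. If it also takes the value $\frac12$ or $2$, then
$$c\le\int_{\{1/2\le J\le2\}}|\log J|\,|(\log J)_y|\,dy\le C\e H .$$
This proves the first claim. Next, $\|J^{-\ga/2}-1\|_{L^\infty}^2\le C\e^2\cD$. If $\e^2\cD$ is small, we therefore have $\frac12\le J\le2$, and Poincar\'e's inequality gives $H\le C\cD$. Hence $\cD\ge c_2\min(H,\e^{-2})$.

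Put $H_*=8F^2/c_2$, which is at most $\e^{-2}$ if $c_1$ is small. By \eqref{BD}, for $t\ge s$,
\begin{equation}\label{super}
\cL(1+H+t-s)^4\le4(1+H+t-s)^3(8F^2-\cD)\le0\qquad\text{while }H\ge H_* .
\end{equation}
Fix $t$. For integers $0\le j\le t$, let $S_j$ be the event that the last time in $[0,t]$ at which $H\le H_*$ lies in $(t-j-1,t-j]$. Let $\tau_j$ be the first time not less than $\max(t-j-1,0)$ at which $H\le H_*$. Using \eqref{super} from time $t-j$, and then Lemma \ref{Lito} from time $\tau_j$, we get
$$\E\big[(1+H(t)+j)^4;S_j\big]\le\E\big[(1+H(t-j))^4;\tau_j\le t-j\big]\le CF^8 .$$
So $\E[H(t)^2;S_j]\le CF^8(1+j)^{-2}$. By \eqref{super} with $s=0$, the event that $H>H_*$ on all of $[0,t]$ contributes at most $(1+H(0))^4(1+t)^{-2}$. Summation over $j$ finishes the proof. \fin

\begin{lem}\label{L7} Let $F\le L\le c_1/\e$, and let the initial datum be random with $\E H(0)^2\le CF^8$. There is a solution $b$ of \eqref{B} such that, for $0\le t\le L$,
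$$\E\|b(t)\|^4\le CF^8,\qquad\E\min\big(1,\|z(\cdot+t/\e,t)-b(t)\|_{-1}\big)\le C\big(F^4L^{-1}+L^N\sqrt\e\big).$$
\end{lem}
\pf Take $b(0)=\tilde z(0)=z(0)$ if $H(0)\le L$, and $b(0)=\tilde z(0)=0$ otherwise. Then $\|b(0)\|^2\le CH(0)$, and Lemma \ref{Lito} gives the first bound. The event $H(0)>L$ has probability at most $CF^4/L$, so we may condition on a datum with $H(0)\le L$.

By Lemma \ref{Lito}, the quantity
$$\sup_{[0,L]}\big(H+\|b\|^2+\|\tilde z\|^2\big)+\int_0^L\cD\,dt$$
has norm at most $C_lL^3$ in $L^l(\PP)$ for every $l$. If $\tau$ is the first time at which $H>c_1/\e$, it follows that $\PP(\tau\le L)\le C\e L^3$. Before $\tau$ we have $\frac12\le\rho\le2$, and so $\cK^2\le C(1+H)$ and $\fd^2\le C(1+\cD)$.

Replace $g_k$ by $g_k1_{t<\tau}$ in the definition of $\chi$. By \eqref{res} and Lemma \ref{Lito}, the second moment of $\sup_{[0,L]}\|\chi\|^2+\int_0^L\|\chi_x\|^2dt$ is at most $CL^N$. On $\{\tau>L\}$, equation \eqref{geq} holds on $[0,L]$. Lemma \ref{Llin} (i), \eqref{res} and H\"older's inequality give
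$$\E\big[\|z(t)-\tilde z(t)\|_{-1};\tau>L\big]\le C\e L^N .$$
The right-hand side of \eqref{heq} is bounded in $\|\cdot\|_{-1}$ by $C(1+\|\beta\|)\|\Delta\|$. So Lemma \ref{Llin} (i) and \eqref{Del} give $\E\|\tilde b(t)-b(t)\|_{-1}\le C\sqrt\e L^N$. The lemma follows. \fin

\noindent{\bf Proof of Theorem \ref{T5}.} We return to the original variables. The symbols $F$ and $H$ still refer to the system rescaled by \eqref{scale}, so that $F\le C\mu^{-3/2}\le C\e^{-3\delta/2}$ and $\e'\le\e$. Constants are now independent of $\mu$.

We may assume that $\e$ is small. Take $N\ge1$ from Lemma \ref{L7}, and set $L=\e^{-1/(4N)}$ and $\delta_1=1/(8N)$. If $\delta$ is small, then $F^8\le L\le c_1/\e'$. By Lemma \ref{L6}, we can apply Lemma \ref{L7} starting from any sufficiently large time $t$. We obtain a solution $b$ of \eqref{B} such that
\begin{equation}\label{close}
\E\,\mathsf d(s)\le C\e^{\delta_1}\quad\text{for }0\le s\le L/\mu,\qquad\mathsf d(s)=\min\big(1,\|z(\cdot+s/\e,t+s)-b(s)\|_{-1}\big).
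\end{equation}
Take $s=L$. By Lemma \ref{Lbor} (i) and the translation invariance of $\fm_\mu$, assertion (i) holds with $\omega(\e)=C\e^{\delta_1}+\omega_1(\e^{-1/(4N)})$.

For (ii), we may assume $3T_0\le L$. By \eqref{pinsker}, $\|z\|_{L^1}^2\le CH$. Hence Lemmas \ref{L6} and \ref{L7} bound the fourth moments of $\hat z(n,t+s)$ and $\hat b(n,s)$ by $CF^8\le C\mu^{-12}$. Translations do not change $|\hat z(n)|$, so
$$\big||\hat z(n,t+s)|^2-|\hat b(n,s)|^2\big|\le Cn\,\mathsf d(s)\big(1+|\hat z(n,t+s)|^2+|\hat b(n,s)|^2\big).$$
For $1\le k\le1/\mu$ and $\delta\le\delta_1/20$, \eqref{close} and the Cauchy-Schwarz inequality now give
$$\big|\mathsf E_k[z](t+2T_0)-\mathsf E_k[b](2T_0)\big|\le C\e^{\delta_1/2}\mu^{-7}\le C\mu^3\le C\mu k^{-2}.$$
If $\mu_0$ is small, (ii) follows from Lemma \ref{Lbor} (ii). \fin

\section{Global existence}
\noindent{\bf Proof of Theorem \ref{T1}.} The change of variables $x=\eta(y,t)$ preserves the stated regularity, so it suffices to solve \eqref{Lag}. Fix a path $\xi\in C([0,\infty);H^2\cap H^1_0)$ and put $\bar v=v-\xi(\eta,t)$. Since $\eta$ is $C^1$ in time, \eqref{Lag} is equivalent to the deterministic system
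\begin{equation}\label{path}
\eta_t=v=\bar v+\xi(\eta,t),\qquad\bar v_t=\Big(\frac{\bar v_y}J+\xi_x(\eta,t)-p\Big)_y-\xi_x(\eta,t)v,\qquad\bar v|_{y=0,1}=0 .
\end{equation}
In this section the constants may depend on $\e$ and on the path.

Given $v$ in a ball of $L^\infty(0,T;H^1_0)\cap L^2(0,T;H^2)$, put $\eta=\eta_0+\int_0^tv\,ds$. Then $\|J-J_0\|_{H^1}\le C\sqrt T$. Solve the second equation in \eqref{path}, which is now linear in $\bar v$. Multiplying it by $\bar v_{yy}$ and using $\|\bar v_y\|^2_{L^\infty}\le2\|\bar v_y\|\|\bar v_{yy}\|$, we get
\begin{equation}\label{H1}
\frac d{dt}\|\bar v_y\|^2+c\|\bar v_{yy}\|^2\le C(1+\|v\|^2+\|\bar v_y\|^2),
\end{equation}
where $c,C$ depend only on $\|J\|_{H^1}$, $\min J$ and $\|\xi\|_{H^2}$. Hence the map $v\mapsto\bar v+\xi(\eta,t)$ preserves a large ball if $T$ is small. For two inputs $v_1,v_2$ we have
$$\|\eta_1-\eta_2\|_{L^\infty H^1}+\|\xi_x(\eta_1,t)-\xi_x(\eta_2,t)\|_{L^\infty L^2}\le C\sqrt T\,\|v_1-v_2\|_{L^2H^1}.$$
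Here we used that convex combinations of $\eta_1$ and $\eta_2$ have Jacobians bounded below. Since $\bar v_y\in L^2L^\infty$, the $L^2$ energy estimate for $\bar v_1-\bar v_2$ shows that the map is a contraction in $L^2H^1$ for small $T$. This gives a unique local solution, which continues as long as $\|J\|_{H^1}$, $\|J^{-1}\|_{L^\infty}$ and $\|v\|_{H^1}$ stay bounded.

We bound these quantities on any finite time interval. First,
$$\frac d{dt}\int\Big(\frac{\bar v^2}2+P(J)\Big)+D=\int\xi_x(\eta,t)(v_y-Jp-v\bar v).$$
Since $\|v_y\|_{L^1}\le D^{1/2}$ and $\int Jp=a+(\ga-1)\int P$, Gronwall's inequality bounds the energy. The computation which led to \eqref{zeta} shows that $\bar\zeta=\log J-B[\bar v]$ satisfies
$$\bar\zeta_t=p-\int(Jp+v\bar v)+B[\xi_x(\eta,t)v].$$
Thus $e^{\ga\bar\zeta}$ solves a linear ordinary differential equation with a bounded coefficient and a bounded nonnegative source. So $J$ is bounded from above and below. Next, $\bar w=-\bar\zeta_y$ satisfies $\bar w_t=\ga p(\bar v-\bar w)-\xi_x(\eta,t)v$, which bounds $\|J\|_{H^1}$. Finally, \eqref{H1} bounds $\|v\|_{H^1}$, and the solution is global.

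By construction, the solution at time $t$ is a measurable function of the datum and of $\xi|_{[0,t]}$. The Markov property follows from uniqueness and from the independence of the increments of $\xi$. \fin

\end{document}
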